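\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmq}[thm]{Remark}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\ma}{\mathfrak{a}}
\newcommand{\mb}{\mathfrak{b}}
\newcommand{\md}{\mathfrak{d}}
\newcommand{\me}{\mathfrak{e}}
\newcommand{\mg}{\mathfrak{g}}
\newcommand{\mh}{\mathfrak{h}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\mn}{\mathfrak{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\hw}{\widehat{\mathbf{w}}}
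\newcommand{\bd}{\mathbf{d}}
\newcommand{\act}{\triangleright}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Ad}{\mathrm{Ad}}

\title[Dynamical $r$-matrices over an arbitrary base]
{Quantization of dynamical $r$-matrices over an arbitrary base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every classical dynamical $r$-matrix over a Poisson-Lie group, and more generally over any Poisson base algebra in the sense of Donin and Mudrov, is the semi-classical limit of a dynamical twist. No nondegeneracy and no splitting is assumed. For a sub-bialgebra of a coboundary Lie bialgebra the twist is equivariant in the usual sense. In general the embedding of quantum groups has to be deformed along with the twist, as two five-dimensional examples show.
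\end{abstract}

\maketitle

\section*{Introduction}

Let $\mh\subset\mg$ be finite dimensional Lie algebras over a field $\kk$ of characteristic zero. Fix a Lie bialgebra structure $\delta_\mh$ on $\mh$ and a Lie quasi-bialgebra structure $(\delta_\mg,Z)$ on $\mg$. The latter consists of a $1$-cocycle $\delta_\mg:\mg\to\wedge^2\mg$ and an element $Z\in\wedge^3\mg$ such that the derivation $d_\mg$ of $\wedge\mg$ extending $\delta_\mg$ satisfies $d_\mg^2=-[Z,-]$ and $d_\mg Z=0$. Thus $(\mg,\delta_\mg)$ is a Lie bialgebra exactly when $Z$ is invariant. The two cobrackets need not agree on $\mh$.

Let $\md=\mh\oplus\mh^*$ be the double, with dual bases $(h_i)$ and $(\xi^i)$. A {\em Poisson base algebra} \cite{DM} is a commutative unital algebra $L$ with an action of $\md$ by derivations, written $x\act$ for $x\in\mh$ and $-\partial^i$ for $\xi^i$, such that
\begin{equation}\label{eq:base}
\sum_i\big((\partial^i\ell)(h_i\act\ell')+(h_i\act\ell)(\partial^i\ell')\big)=0\qquad(\ell,\ell'\in L)\,.
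\end{equation}
The main examples are the algebras of smooth, meromorphic or formal functions on an open subset of the dual Poisson-Lie group $H^*$. A {\em dynamical $r$-matrix over $L$} is an element $r\in\wedge^2\mg\otimes L$ satisfying
\begin{gather}
x\act r+[x,r]=\delta_\mh(x)-\delta_\mg(x)\qquad(x\in\mh)\,,\label{eq:inv}\\
\frac12[r,r]-d_\mg r-\sum_ih_i\wedge\partial^ir=Z\,.\label{eq:cdybe}
\end{gather}
If both cobrackets vanish and $L=\mO_U$ with $U\subset\mh^*$ open, this is the usual notion, and we speak of a {\em linear base}. If $\mh$ is a sub-bialgebra of a Lie bialgebra $\mg$ and $L$ consists of functions on $H^*$, then $-r$ is a {\em Poisson-Lie dynamical $r$-matrix} in the sense of Enriquez, Etingof and Marshall \cite{EEM1}. \\

On the quantum side, let $\cH$ be a quantized enveloping algebra of $(\mh,\delta_\mh)$. Let $(\cU,\Delta,\Phi)$ be a quasi-bialgebra quantizing $(\mg,\delta_\mg,Z)$: it is a flat deformation of $U\mg$ with $\Delta-\Delta^{op}=\hbar\delta_\mg+O(\hbar^2)$ on lifts of $\mg$, $\Phi=1+O(\hbar^2)$ and $\Alt(\Phi)=\hbar^2Z+O(\hbar^3)$. Following \cite{DM}, a {\em quantization of $L$} is an $\cH$-module algebra $\cL=L[[\hbar]]$ deforming $L$, which is also a comodule algebra for a coaction
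$$
\gamma(\ell)=\ell_{(-1)}\otimes\ell_{(0)}=1\otimes\ell+\hbar\sum_ih_i\otimes\partial^i\ell+O(\hbar^2)\,,
$$
and in which, for $h\in\cH$ and $\ell,\ell'\in\cL$,
\begin{gather}
(h_{(1)}\act\ell)_{(-1)}h_{(2)}\otimes(h_{(1)}\act\ell)_{(0)}=h_{(1)}\ell_{(-1)}\otimes h_{(2)}\act\ell_{(0)}\,,\label{eq:yd}\\
\ell\ell'=(\ell_{(-1)}\act\ell')\ell_{(0)}\,.\label{eq:comm}
\end{gather}
By (\ref{eq:yd}), $\gamma$ and the coproduct of $\cH$ combine into an algebra morphism $\gamma:\cS\to\cH\otimes\cS$ on the smash product $\cS=\cL\rtimes\cH$.

We call {\em dynamical embedding} a linear map $\varphi:\cH\to\cU\otimes\cL$, equal to the inclusion $U\mh\subset U\mg\otimes1$ modulo $\hbar$, for which
$$
\Gamma:\cS\longrightarrow\cU\otimes\cS\,,\qquad\Gamma(s)=\varphi(s_{(-1)})(1\otimes s_{(0)})
$$
is an algebra morphism. It is {\em constant} if it takes values in $\cU\otimes1$, and is then just an algebra morphism $\cH\to\cU$. A {\em dynamical twist quantization} of $r$ consists of a dynamical embedding and an element $J=1+O(\hbar)$ of $\cU\otimes\cU\otimes\cL$ such that
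\begin{gather}
J-J^{2,1,3}=\hbar r+O(\hbar^2)\,,\label{eq:T1}\\
J\cdot(\id\otimes\Gamma)\Gamma(s)=(\Delta\otimes\id)\Gamma(s)\cdot J\qquad(s\in\cS)\,,\label{eq:T2}\\
J^{12,3,4}J^{1,2,34}=\Phi^{-1}J^{1,23,4}J^{2,3,4}\,.\label{eq:T3}
\end{gather}
Here $J^{12,3,4}=(\Delta\otimes\id\otimes\id)(J)$, and $J^{1,2,34}=(\id\otimes\id\otimes\Gamma)(J)$ is the dynamical shift. When $\varphi$ is the inclusion of a sub-bialgebra, (\ref{eq:T2}) says that $J$ is $\cH$-equivariant, and we recover the customary definition. Our main result is the following.

\begin{thm}\label{main}
There are quantizations $\cH$, $\cL$ and $\cU$, depending only on $\mh$, on $(\mh,L)$ and on $\mg$ respectively, for which every dynamical $r$-matrix over $L$ has a dynamical twist quantization. If $Z=0$ then $\Phi=1$.
\end{thm}

Under a mild cohomological condition the embedding can be made constant.

\begin{thm}\label{thm:constant}
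Assume that the cocycles $\delta_\mh$ and $\delta_{\mg|\mh}$ of $\mh$ with values in $\wedge^2\mg$ are coboundaries.
\begin{itemize}
\item[(1)] In Theorem \ref{main} one can take $\varphi$ constant and independent of $L$ and $r$.
\item[(2)] Suppose moreover that $(\mg,\delta_\mg)$ is a Lie bialgebra with sub-bialgebra $\mh$, and that $Z=0$ or $\delta_\mg$ is a coboundary. Then $(\cU,\Delta)$ is a Hopf algebra, $\Phi$ is invariant, and one can take for $\varphi$ the inclusion of a Hopf subalgebra.
\end{itemize}
\end{thm}

For the two standard bases we identify $\cL$ with the expected algebra, which gives:

\begin{cor}\label{cor}
{\rm(1)} Let $\mh$ be any sub-bialgebra of a coboundary Lie bialgebra $\mg$. Then every Poisson-Lie dynamical $r$-matrix in $\wedge^2\mg\otimes\kk[[H^*]]$, for any $Z$, has a quantization in the sense of \cite[\S1.6]{EEM1}.

{\rm(2)} Every dynamical $r$-matrix $r:U\to\wedge^2\mg$ over a linear base is quantized by an $\mh$-equivariant twist $J:U\to\otimes^2U\mg[[\hbar]]$ for the Poincar\'e-Birkhoff-Witt star-product, with an associator depending only on $(\mg,Z)$ and trivial if $Z=0$.
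\end{cor}

The coboundary hypothesis cannot be dropped.

\begin{thm}\label{thm:counter}
{\rm(1)} There is a five-dimensional Lie bialgebra $\mg=\mh$ with a constant Poisson-Lie dynamical $r$-matrix, for $Z=0$, that has no quantization in the sense of \cite{EEM1}, whatever the quantization of $\mg$ and the associator.

{\rm(2)} There is a five-dimensional Lie bialgebra $\mh$ with a rational symplectic dynamical $r$-matrix on $H^*$, for $\mg=\mh$, $\delta_\mg=0$ and $Z=0$, such that no quantization of $\mh$ has a constant embedding into $U\mg[[\hbar]]$.
\end{thm}

Theorems \ref{main} and \ref{thm:constant} generalize the main theorem of Alekseev and Calaque \cite{AC}, which is the case of a linear base with $Z=0$ and $r$ symplectic. Over a linear base the problem was raised by Xu \cite{X2}, and other cases were settled in \cite{X1,EE1,EE2,C,H2}; see also \cite{ENST} for the related problem of quantum momentum maps. Over a nonlinear base, quantizations were constructed for Levi subalgebras \cite{DM}, for polarized nondegenerate splittings \cite{EEM1} and for the $r$-matrix of Balog, Feh\'er and Palla \cite{EEM2}.

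In the proof we resolve $\mg$ by a graded Lie bialgebra in which $r$ becomes an odd element of square zero. This element survives quantization, where it can be conjugated to a constant one, and $J$ is the dynamical coboundary of the conjugating element. The resolution goes back to Tamarkin \cite{T}, and Halbout \cite{H1} used it to quantize constant twists. Obtaining a dynamical twist as a coboundary is the vertex-IRF method \cite{EN}, and the idea that a dynamical $r$-matrix is a morphism is due to Safronov \cite{Sa}. That base algebras and Lie quasi-bialgebras can be quantized is known \cite{DM,EH,SS}, but we need particular models. \\

Section 1 constructs $\cL$, and Section 2 proves Theorem \ref{main}. Section 3 contains the proofs of Theorem \ref{thm:constant} and Corollary \ref{cor}. The examples of Theorem \ref{thm:counter} are in Section 4. \\

\noindent{\bf Notations. }
We write $\Alt$ for the signed sum over all permutations and identify $x_1\wedge\cdots\wedge x_n$ with $\Alt(x_1\otimes\cdots\otimes x_n)$. Tensor products of $\kk[[\hbar]]$-modules are completed, and the Koszul sign rule is in force. Counits and antipodes are denoted by $\varepsilon$ and $S$. A {\em biderivation} is a derivation which is also a coderivation.

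\section{Quantization of base algebras}

\subsection{The quantization functor}\label{sec:Q}

We use the Etingof-Kazhdan theorem \cite{EK} in the form given by \v{S}evera \cite[Theorems 1 and 2]{S}. It depends on a Drinfeld associator, which we choose even. Such associators exist \cite{Dr2}, and evenness is only needed in \S\ref{sec:PL}.

The dimodules over a Lie bialgebra $\ma$ (in finite dimension, the modules over its double) form a braided category $\cD_\ma$. Its constraints are series in $\hbar t$, where $t$ is the canonical symmetric element. The dimodule $M=U\ma$, whose coaction kills $1$ and equals $\delta$ on $\ma$, is a cocommutative coalgebra in $\cD_\ma$. The functor $\sF(Y)=Y/\ma Y$ is braided comonoidal for the projections $c:\sF(Y\otimes Y')\to\sF(Y)\otimes\sF(Y')$, and the coproduct of $M$ induces natural isomorphisms
$$
\tau:\sF(Y\otimes M\otimes Y')\longrightarrow\sF(Y\otimes M)\otimes\sF(M\otimes Y')\,.
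$$
Then $U_\hbar\ma:=\sF(M\otimes M)$ is a Hopf algebra quantizing $\ma$, with product $\sF(\id\otimes\varepsilon\otimes\id)\circ\tau^{-1}$. It is identified with $U\ma[[\hbar]]=\Sym(\ma)[[\hbar]]$ by $[a\otimes b]\mapsto S(a)b$, and has the usual unit and counit.

The structure maps are given by universal formulas \cite[\S5]{S}: the coefficient of $\hbar^n$ is built from brackets, permutations and exactly $n$ cobrackets. So they apply in any $\kk$-linear symmetric monoidal category with direct sums and images of projectors. Morphisms of Lie bialgebras, and biderivations of any degree, extend to $U_\hbar\ma$ through their action on $\Sym(\ma)$.

The formulas can also be evaluated at $\hbar=1$ when $\ma$ has a nonnegative weight which the bracket does not raise and the cobracket strictly lowers, for then all sums are finite. We write $Q(\ma)$ for the resulting Hopf algebra. In this notation $U_\hbar\ma=Q(\ma[[\hbar]],\hbar\delta)$.

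\begin{lem}\label{lem:prim}
If $x\in\ma$ and $\delta(x)=0$, then $x$ is primitive in $U_\hbar\ma$, and left and right multiplication by $x$ are the same as in $U\ma$. This also holds in $Q(\ma)$.
\end{lem}
\begin{proof}
An operation with the single input $x$ and at least one cobracket begins with $\delta(x)$, so $x$ is primitive. The coaction of $M$ kills $x$, hence right multiplication $R_x$ is an endomorphism of the dimodule $M$. By naturality of $\tau$, the operators $\sF(\id\otimes R_x)$ and $\sF(R_x\otimes\id)$ commute with the deformed left and right multiplications respectively. Writing $*$ for the deformed product, this means $a*(bx)=(a*b)x$ and $(xb)*a=x(b*a)$. Take $b=1$.
\end{proof}

From now on $\cH=U_\hbar\mh$, except in Section 4.

\subsection{The Lie bialgebra of a base algebra}

Let $W=L^*[-1]$ be the full dual of $L$, placed in degree $1$. We work with direct sums of linearly compact spaces, so that $L^*\otimes L^*=(L\otimes L)^*$. A continuous map $L^*\to E$ will be written as an element of $E\otimes L$; this is literally correct when $E$ is a direct sum of finite dimensional spaces. Such elements are multiplied, and acted upon by $\md$, through the factor $L$. Let $\bw\in W\otimes L$ correspond to the identity.

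Let $\mn$ be the free graded Lie algebra on $W$, and let $\ma=\mh\ltimes\mn$ with $[x,\bw]=-x\act\bw$ for $x\in\mh$.

\begin{lem}\label{lem:a}
There are a Lie bialgebra structure $\delta$ on $\ma$ extending $\delta_\mh$, and a biderivation $D$ of degree $1$ and square zero vanishing on $\mh$, such that
$$
\delta\bw=\sum_i(\partial^i\bw\otimes h_i-h_i\otimes\partial^i\bw)\,,\qquad D\bw=\frac12[\bw,\bw]\,.
$$
\end{lem}
\begin{proof}
The co-Jacobi identity on $W$ says that $\xi^i\mapsto-\partial^i$ is an action of $\mh^*$. The cocycle condition on $\mh\times W$ is the relation
$\sum_i([x,\xi^i]\otimes h_i+\xi^i\otimes[x,h_i])=-\delta_\mh(x)$ of the double. As $\mn$ is free, $\delta$ extends uniquely to a cocycle on $\ma$. Its co-Jacobiator is a cocycle vanishing on generators, hence is zero.

The derivation $D$ exists because $\mh$ acts on $L$ by derivations, and $D^2=0$ because $L$ is associative. Finally,
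\begin{align*}
\delta(D\bw)=\bw\cdot\delta\bw
={}&\sum_i\big([\bw,\partial^i\bw]\otimes h_i-h_i\otimes[\bw,\partial^i\bw]\big)\\
&-\sum_i\big(\partial^i\bw\otimes(h_i\act\bw)+(h_i\act\bw)\otimes\partial^i\bw\big)\,.
\end{align*}
The first sum is $(D\otimes\id+\id\otimes D)\delta\bw$, and the second one vanishes by (\ref{eq:base}).
\end{proof}

\subsection{The quantum base algebra}

Let $\cA=U_\hbar\ma$. It is a differential graded Hopf algebra with $\cA^0=\cH$ and $D\cH=0$.

\begin{prop}\label{prop:L}
There are a quantization $\cL$ of $L$ and an element $\hw=\bw+O(\hbar)$ of $\cA^1\otimes\cL$, both natural in $L$, such that for $h\in\cH$
\begin{equation}\label{eq:R}
\hw\,h=h_{(1)}(h_{(2)}\act\hw)\,,\qquad\hw^{12,3}=\hw^{1,23}+\hw^{2,3}\,,\qquad D\hw=\hw\,\hw\,,
\end{equation}
where $\hw^{1,23}=(\id\otimes\gamma)(\hw)$. At each order in $\hbar$ the structure maps of $\cL$ are composed of elements of $U\md$ and of the product of $L$.
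\end{prop}
\begin{proof}
The projection $\cA\to\cH$ gives a left coaction $X\mapsto X_{(-1)}\otimes X_{(0)}$ of $\cH$ on $\cA$. For $w\in W$ the element $\hat w=S(w_{(-1)})w_{(0)}=w+O(\hbar)$ is coinvariant, and this defines $\hw$. The map
\begin{equation}\label{eq:pbw}
\cH\otimes W^{\otimes n}\longrightarrow\cA^n\,,\qquad h\otimes w_1\otimes\cdots\otimes w_n\longmapsto h\hat w_1\cdots\hat w_n
\end{equation}
is an isomorphism, since it is one modulo $\hbar$. It identifies the coinvariants with $W^{\otimes n}[[\hbar]]$. These are stable under the right adjoint action $X\mapsto S(h_{(1)})Xh_{(2)}$, under the right coaction of $\cH$, and under $D$. We get maps $W\otimes\cH\to W$, $W\to W\otimes\cH$ and $W\to W\otimes W$ over $\kk[[\hbar]]$. Their transposes are an action, a coaction and a product on $\cL=L[[\hbar]]$, and (\ref{eq:R}) holds by construction. So do naturality and the last assertion. The action and the product deform those of $L$, and the first order term of $\gamma$ is read off from $(\Delta-\Delta^{op})\hat w=\hbar\delta(w)+O(\hbar^2)$.

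The axioms follow by comparing coefficients in (\ref{eq:pbw}). Associativity is $D^2\hw=0$. Applying $D$ to the first relation in (\ref{eq:R}) shows that $\cL$ is a module algebra, and applying the coproduct to it gives (\ref{eq:yd}) in bidegree $(1,0)$. Applying $D$ to the second relation gives
$$
(\hw^{1,23}+\hw^{2,3})^2=(\hw\hw)^{1,23}+(\hw\hw)^{2,3}\,.
$$
In bidegree $(2,0)$ this says that $\gamma$ is multiplicative. In bidegree $(1,1)$ it says that $\gamma(\ell)\hw=\hw\gamma(\ell)$ for all $\ell$. Moving $\cH$ to the left by the first relation and applying its counit, we obtain (\ref{eq:comm}).

For $L=\kk$, Lemma \ref{lem:prim} gives $\hw=\bw$ and $\cL=\kk[[\hbar]]$. So for any $L$, by naturality, $1\in\cL$ is an invariant and coinvariant idempotent. Multiplication by it is a projector congruent to the identity, hence $1$ is a unit.
\end{proof}

\section{Quantization of dynamical $r$-matrices}

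\subsection{A resolution of $\mg$}

Let $V=\bigoplus_{n\geq1}\wedge^n\mg$, with $\wedge^n\mg$ in degree $n-1$ and with the Schouten bracket. Let $(\mb,\delta')$ be the cofree conilpotent graded Lie coalgebra on $V$, and $\pr:\mb\to V$ the projection. A word with $n+1$ entries from $V$ has {\em weight} $n$, so that $V=\ker\delta'$ is the part of weight $0$.

The following facts are standard \cite{T,H1}. There is a unique bracket making $\mb$ a Lie bialgebra and $\pr$ a Lie algebra morphism, and it preserves the weight. (Dually, the cobracket of $V^*$ extends to a cocycle on the free Lie algebra.) The coderivation $d_0$ defined by
\begin{equation}\label{eq:d0}
\pr\circ d_0=\tfrac12\,\mu\circ(\pr\otimes\pr)\circ\delta'\,,\qquad\mu(a\otimes b)=(-1)^{|a|}a\wedge b\,,
\end{equation}
is a biderivation of degree $1$ and square zero. The complex $(\mb,d_0)$ is the Harrison complex of the free graded commutative algebra $\wedge\mg$, so its cohomology is $\mg\subset V$, in degree $0$.

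The operator $d_\mg$ on $V$ induces a biderivation of $\mb$ which anticommutes with $d_0$. Thus $d=d_0-\hbar d_\mg$ satisfies $d^2=-\hbar^2[Z,-]$ and $dZ=0$. These are the Jacobi identities needed to define a Lie bialgebra $\tilde\mb=(\mb\oplus\kk\bd)[[\hbar]]$, with $\bd$ of degree $1$, by
$$
[\bd,X]=dX\quad(X\in\mb)\,,\qquad\tfrac12[\bd,\bd]=-\hbar^2Z\,,\qquad\delta'\bd=0\,.
$$
Giving weight $0$ to $\bd$, we can form the graded Hopf algebras
$$
\cB=Q(\mb)[[\hbar]]\subset\tilde\cB=Q(\tilde\mb)\,,
$$
whose coproduct we denote by $\Delta'$. By Lemma \ref{lem:prim}, $\bd$ is primitive, $\bd^2=-\hbar^2Z$, the commutator with $\bd$ acts on $\cB$ as $d$, and $U\mg$ is a Hopf subalgebra of $Q(\mb)$.

The natural action of $GL(\mg)$ grades $\mb$ and $\Sym(\mb)$ by polynomial degree, which we call the {\em length}. It is preserved by $\delta'$ and $d_0$, and lowered by the bracket.

\begin{lem}\label{lem:K}
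{\rm(1)} There are $U\mg$-bimodule endomorphisms $\varpi$ and $K$ of $Q(\mb)$, not raising the length, such that $\varpi$ is a projector onto $U\mg$ and
$$
d_0K+Kd_0=\id-\varpi\,,\qquad\varpi K=K\varpi=0\,,\qquad\varepsilon\varpi=\varepsilon\,.
$$

{\rm(2)} If $X\in Q(\mb)^0$ and $d_0X\in\wedge^2\mg$, then $(\Delta'-\Delta'^{op})X=d_0X$ in $\mg\otimes\mg$.
\end{lem}
\begin{proof}
(1) Write $\mb=\mg\ltimes\mm$, where $\mm$ is the part of length at least $2$. The complex $\mm$ is acyclic, so it has a $GL(\mg)$-equivariant contraction. This induces an equivariant contraction $K_\mm$ of $\Sym(\mm)$ onto $\kk$. By Lemma \ref{lem:prim}, $Q(\mb)=U\mb=\Sym(\mm)\otimes U\mg$ as a complex of $U\mg$-bimodules. Take $K=K_\mm\otimes\id$ and $\varpi=\varepsilon\otimes\id$.

(2) The part of $\mb$ of degree $0$ and weight $1$ is mapped isomorphically onto $\wedge^2\mg$ by $\delta'$. On it $d_0=\delta'$ by (\ref{eq:d0}), and $\Delta'-\Delta'^{op}=\delta'$ for weight reasons. By (1), $X$ is the sum of such an element and of an element of $U\mg$, where both sides vanish.
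\end{proof}

\subsection{Dynamical $r$-matrices as morphisms}

\begin{prop}\label{prop:Theta}
A dynamical $r$-matrix $r$ over $L$ defines a morphism of Lie bialgebras $\Theta:(\ma[[\hbar]],\hbar\delta)\to\tilde\mb$ such that $\Theta D=0$ and
$$
\Theta(x)\in x+\hbar\mb[[\hbar]]\quad(x\in\mh)\,,\qquad\Theta(\bw)\in\bd\otimes1+\hbar r+\hbar^2(\mb\otimes L)[[\hbar]]\,.
$$
Its restriction to $\mh$ depends only on $\delta_\mh$ and on the inclusion $\mh\subset\mg$.
\end{prop}
\begin{proof}
The Lie coalgebra $(\mh\oplus W,\hbar\delta)$ is conilpotent modulo each power of $\hbar$. Hence the map $x\mapsto x$, $\bw\mapsto\hbar r$ to $V[[\hbar]]$ lifts uniquely to a Lie coalgebra morphism to $\mb[[\hbar]]$. Let $u=\hbar r+O(\hbar^2)$ be the image of $\bw$, and replace it by $\bd\otimes1+u$. Since $\partial^i1=0$, the resulting map $\Theta:\mh\oplus W\to\tilde\mb$ still preserves cobrackets.

For $x\in\mh$ and $y\in\mh\oplus W$ put $E(x,y)=[\Theta x,\Theta y]-\Theta[x,y]\in\mb[[\hbar]]$. Clearly $\pr\,E(x,y)=0$ for $y\in\mh$. By (\ref{eq:d0}) we have $\pr(d\,\Theta x)=\hbar(\delta_\mh-\delta_\mg)(x)$, so that
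$$
\pr\,E(x,\bw)=\hbar\big(\delta_\mg(x)-\delta_\mh(x)+[x,r]+x\act r\big)=0
$$
by (\ref{eq:inv}). The cocycle conditions in $\ma$ and $\tilde\mb$ express $\delta'E(x,y)$ as $\hbar$ times a sum of terms linear in $E$. Since $\pr$ and $\delta'$ have no common kernel, $E=O(\hbar^n)$ implies $E=O(\hbar^{n+1})$, and thus $E=0$. So $\Theta$ extends to a Lie algebra morphism on $\ma$. It preserves cobrackets because it does so on generators.

Next, $\Theta D\bw=-\hbar^2Z+du+\frac12[u,u]$. Formula (\ref{eq:d0}) gives $\pr(d_0u)=-\hbar^2\sum_ih_i\wedge\partial^ir$, whence
$$
\pr(\Theta D\bw)=\hbar^2\Big(\frac12[r,r]-d_\mg r-\sum_ih_i\wedge\partial^ir-Z\Big)=0\,.
$$
Moreover $\delta'(\Theta D\bw)=\hbar\sum_i\partial^i(\Theta D\bw)\wedge\Theta h_i$ by Lemma \ref{lem:a}. The same induction gives $\Theta D\bw=0$, and so $\Theta D=0$.
\end{proof}

We obtain a morphism of Hopf algebras $\Sym(\Theta):\cA\to\tilde\cB$ which kills the image of $D$. Let $\psi:\cH\to\cB^0$ be its restriction, and set
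$$
\gamma'=(\psi\otimes\id)\gamma:\cS\longrightarrow\cB^0\otimes\cS\,,\qquad\nabla_r=\Sym(\Theta)(\hw)\in\tilde\cB^1\otimes\cL\,.
$$
Superscripts on elements of $\tilde\cB^{\otimes n}$ and $\tilde\cB^{\otimes n}\otimes\cL$ will refer to $\Delta'$ and $\gamma'$, except for those on $J$.

\begin{rmq}\label{rmq:const}\emph{
The vanishing of $E$ only used (\ref{eq:inv}). Taking $L=\kk$, we see that if $\rho\in\wedge^2\mg$ satisfies $[x,\rho]=\delta_\mh(x)-\delta_\mg(x)$ on $\mh$, then $\bd+\hbar\rho$ commutes with $\Theta(\mh)$. By Lemma \ref{lem:prim} it then commutes with $\psi(\cH)$.
}\end{rmq}

\begin{prop}\label{prop:nabla}
The element $\nabla_r$ lies in $\bd+\hbar r+\hbar^2\cB^1\otimes\cL$. It commutes with $\gamma'(\cS)$, and satisfies $\nabla_r\nabla_r=0$ and $\nabla_r^{12,3}=\nabla_r^{1,23}+\nabla_r^{2,3}$.
\end{prop}
\begin{proof}
Let $W_0\subset W$ consist of the functionals vanishing at $1$. As $\hw=\bw$ for $L=\kk$, naturality gives $\hat w-w\in\hbar(\Sym(\mh)\otimes W_0)[[\hbar]]$. Since $\Theta(W_0)\subset\hbar\mb[[\hbar]]$, the first assertion follows. By (\ref{eq:comm}) and the definition of the smash product,
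\begin{equation}\label{eq:move}
\gamma'(s)X=\psi(s_{(-2)})\,(s_{(-1)}\act X)\,(1\otimes s_{(0)})\qquad(s\in\cS,\ X\in\tilde\cB\otimes\cL)\,.
\end{equation}
The other assertions are now the images of the relations (\ref{eq:R}).
\end{proof}

\subsection{Flat connections}

Let $E=\cB^{\otimes n}\otimes A$, where $A$ is one of $\kk[[\hbar]]$, $\cL$, $\cS$. We write $X^{(j)}$ for $X$ placed in the $j$-th factor. A {\em connection} is an element $\nabla\in\bd^{(1)}+\cdots+\bd^{(n)}+\hbar E^1$. Its square lies in $\hbar E^2$, and $\nabla$ is {\em flat} if the square vanishes. We extend $K$ to $E$ as $K\otimes\id+\varpi\otimes K\otimes\id+\cdots$. Only the reductions of $K$ and $\varpi$ modulo $\hbar$ matter in the next lemma, so they may be replaced there by
$$
K_G=\Ad_G^{-1}\circ K\circ\Ad_G\,,\qquad\varpi_G=\Ad_G^{-1}\circ\varpi\circ\Ad_G\qquad(G\in1+\hbar\cB^0)\,.
$$

\begin{lem}\label{lem:flat}
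{\rm(1)} Starting from any connection, the iteration $\nabla\mapsto\nabla-K(\nabla^2)$ converges to a flat connection.

{\rm(2)} Let $\nabla$ and $\nabla'$ be flat. Iterate $\nabla\mapsto g\nabla g^{-1}$ with $g=1+K(\nabla-\nabla')$. Then the product of the successive $g$ converges to some $T\in1+\hbar E^0$ with $T\nabla T^{-1}=\nabla'$.

{\rm(3)} Let $\nabla_0\in\bd+\hbar\cB^1$ be flat and let $\cU$ be its commutant in $\cB^0$. Then $\cU$ is a flat deformation of $U\mg$, and the commutant of $\nabla_0^{(1)}+\cdots+\nabla_0^{(n)}$ in $E^0$ is $\cU^{\otimes n}\otimes A$.
\end{lem}
\begin{proof}
Modulo $\hbar$ the commutator with any connection is $d_0$, and $d_0K$ is the identity on cocycles of positive degree.

(1) If $\nabla^2=O(\hbar^j)$, its leading term is a cocycle because $[\nabla,\nabla^2]=0$. The new square is $\nabla^2-d_0K(\nabla^2)+O(\hbar^{j+1})=O(\hbar^{j+1})$.

(2) If $b=\nabla-\nabla'=O(\hbar^j)$, its leading term is a cocycle by flatness. The new difference is $b-d_0Kb+O(\hbar^{j+1})=O(\hbar^{j+1})$.

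(3) Let $\nabla$ be flat, and let $X\in E^0$ satisfy $[\nabla,X]=O(\hbar^j)$ with $j\geq1$. The leading term is again a cocycle, so $X-K[\nabla,X]$ commutes with $\nabla$ modulo $\hbar^{j+1}$. Hence the commutant of $\nabla$ in $E^0$, which is closed and saturated, reduces modulo $\hbar$ to the whole kernel $(U\mg)^{\otimes n}\otimes A/\hbar A$ of $d_0$. Both assertions follow.
\end{proof}

The next lemma will allow us to run these iterations equivariantly.

\begin{lem}\label{lem:gauge}
Assume that $\delta_\mh(x)=[x,\rho]$ on $\mh$ for some $\rho\in\wedge^2\mg$. Then there is $G\in1+\hbar\cB^0$ such that $G\psi(\cH)G^{-1}\subset U\mg[[\hbar]]$. In particular $K_G$ and $\varpi_G$ are $\psi(\cH)$-bimodule maps.
\end{lem}
\begin{proof}
Neither $\cB$ nor $\psi$ depends on $(\delta_\mg,Z)$. So we may apply Remark \ref{rmq:const} with $\delta_\mg=0$ and $Z=0$: the derivation $d_0+[b,-]$, where $b=\hbar\rho$, kills $\psi(\cH)$. Conjugation by $G$ replaces $b$ by $GbG^{-1}-d_0(G)G^{-1}$. If $Kb=O(\hbar^j)$ and $G=1+Kb$, this is $b-d_0Kb+O(\hbar^{j+1})$, whose image under $K$ is $O(\hbar^{j+1})$. After infinitely many steps we may therefore assume $Kb=0$.

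Now let $X\in\cB^0$ satisfy $d_0X+[b,X]=0$, and put $Y=X-\varpi X$. As $K$ is a $U\mg$-bimodule map,
$$
Y=Kd_0X=-[Kb,\varpi X]-K[b,Y]=-K[b,Y]\,.
$$
Since $b=O(\hbar)$, this forces $Y=0$.
\end{proof}

\subsection{The quasi-bialgebra $\cU$}\label{sec:U}

If $(\mg,\delta_\mg)$ is a coboundary Lie bialgebra, let $G$ be given by Lemma \ref{lem:gauge} for $\mh=\mg$. Otherwise let $G=1$. Using $K_G$ in Lemma \ref{lem:flat}, we turn $\bd$ into a flat connection $\nabla_0$, and we find $F\in\cB^0\otimes\cB^0$ such that
$$
F\Delta'(\nabla_0)F^{-1}=\nabla_0^{(1)}+\nabla_0^{(2)}\,.
$$
Here $\nabla_0=\bd+O(\hbar^2)$ and $F=1+O(\hbar^2)$, and the iteration keeps $F-1$ in the ideal $\ker\varepsilon\otimes\ker\varepsilon$. If $Z=0$ then $\nabla_0=\bd$ and $F=1$. Let $\cU$ be the commutant of $\nabla_0$ in $\cB^0$, and put
$$
\Delta=\Ad_F\circ\Delta'\,,\qquad\Phi=F^{2,3}F^{1,23}(F^{1,2}F^{12,3})^{-1}\,.
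$$

\begin{prop}
$(\cU,\Delta,\Phi)$ is a quantization of $(\mg,\delta_\mg,Z)$.
\end{prop}
\begin{proof}
The elements of $\Delta(\cU)$ and $\Phi$ commute with $\sum_j\nabla_0^{(j)}$. By Lemma \ref{lem:flat}(3), $\cU$ is thus a sub-quasi-bialgebra of the twist of $\cB^0$ by $F$. A lift $x+\hbar X+O(\hbar^2)\in\cU$ of $x\in\mg$ satisfies $d_0X=\delta_\mg(x)$, so $\Delta$ has the right limit by Lemma \ref{lem:K}(2).

Let $a$, $f$ and $\phi$ be the coefficients of $\hbar^2$ in $\nabla_0$, $F$ and $\Phi$. Then
$$
d_0a=Z\,,\qquad d_0f=\Delta'a-a^{(1)}-a^{(2)}\,,\qquad\phi=f^{2,3}+f^{1,23}-f^{12,3}-f^{1,2}\,,
$$
and all three have length at most $3$. As $\phi\in(\ker\varepsilon)^{\otimes3}$, it lies in $\mg^{\otimes3}$. So we may discard the terms of length less than $3$, and in particular all terms containing a bracket. Extend $\pr$ by zero to $\Sym^j(\mb)$ for $j\neq1$. The bracket-free part of $(\pr\otimes\pr)\Delta'$ is $\frac12(\pr\otimes\pr)\delta'$ on $\mb$, is symmetric on $\Sym^2(\mb)$, and vanishes elsewhere. Since $\mu$ is graded skew-symmetric, we get $\mu(\pr\otimes\pr)\Delta'=\pr\circ d_0$ up to discarded terms. Writing $f=f'\otimes f''$, we conclude that
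\begin{align*}
\Alt(\phi)&=\pr f'\wedge\pr\,d_0f''-\pr\,d_0f'\wedge\pr f''=\mu(\pr\otimes\pr)d_0f\\
&=\mu(\pr\otimes\pr)\Delta'a=\pr\,d_0a=Z\,.\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sec:proofmain}

Both $\nabla_r$ and $\nabla_0\otimes1$ are flat connections for $E=\cB\otimes\cL$. By Lemma \ref{lem:flat}(2) there is $T\in1+\hbar\cB^0\otimes\cL$ with $T\nabla_rT^{-1}=\nabla_0\otimes1$. For any such $T$ we define
$$
\Gamma=\Ad_T\circ\gamma'\,,\qquad J=F^{1,2}\,T^{12,3}\,(T^{2,3}T^{1,23})^{-1}\,.
$$

By (\ref{eq:move}), $\Gamma(s)=\varphi(s_{(-1)})(1\otimes s_{(0)})$ with $\varphi(h)=T\,\psi(h_{(1)})\,(h_{(2)}\act T^{-1})$. Since $\gamma'(\cS)$ commutes with $\nabla_r$, the elements $\Gamma(s)$ commute with $\nabla_0\otimes1$, and so does $\varphi(h)=\Gamma(h_{(1)})(1\otimes Sh_{(2)})$. By Lemma \ref{lem:flat}(3), $\varphi$ takes values in $\cU\otimes\cL$. It is therefore a dynamical embedding.

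The element $F^{1,2}T^{12,3}$ conjugates $\nabla_r^{12,3}$ to $\nabla_0^{(1)}+\nabla_0^{(2)}$. On the other hand $T^{1,23}$ commutes with $\nabla_r^{2,3}$, because $\gamma'(\cL)$ commutes with $\nabla_r$. Hence $T^{2,3}T^{1,23}$ conjugates $\nabla_r^{1,23}+\nabla_r^{2,3}$ to $\nabla_0^{(1)}+\nabla_0^{(2)}$. By Proposition \ref{prop:nabla}, $J$ commutes with $\nabla_0^{(1)}+\nabla_0^{(2)}$, which means that $J\in\cU\otimes\cU\otimes\cL$.

Equation (\ref{eq:T2}) holds because
\begin{align*}
(\id\otimes\Gamma)\Gamma&=\Ad_{T^{2,3}T^{1,23}}\circ(\id\otimes\gamma')\gamma'\,,\\
(\Delta\otimes\id)\Gamma&=\Ad_{F^{1,2}T^{12,3}}\circ(\Delta'\otimes\id)\gamma'\,,
\end{align*}
and $\gamma'$ is a coaction. With $P=T^{123,4}(T^{3,4}T^{2,34}T^{1,234})^{-1}$, substitution of the definitions gives
$$
J^{12,3,4}J^{1,2,34}=F^{1,2}F^{12,3}P\,,\qquad J^{1,23,4}J^{2,3,4}=F^{2,3}F^{1,23}P\,,
$$
which proves (\ref{eq:T3}). Finally, if $T=1+\hbar T_1+O(\hbar^2)$ then $d_0T_1=r$, and
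$$
J-J^{2,1,3}=\hbar\big((\Delta'-\Delta'^{op})\otimes\id\big)T_1+O(\hbar^2)=\hbar r+O(\hbar^2)
$$
by Lemma \ref{lem:K}(2). $\Box$

\section{Constant embeddings}

\subsection{Proof of Theorem \ref{thm:constant}}

(1) Take $G$ as in Lemma \ref{lem:gauge}. Then $K_G$ preserves the commutant of $\psi(\cH)$ in $\cB$, and also the commutant of $\gamma'(\cH)$ in $\cB\otimes\cL$. By hypothesis $\delta_\mh-\delta_{\mg|\mh}$ is a coboundary, so Remark \ref{rmq:const} provides a connection commuting with $\psi(\cH)$. Lemma \ref{lem:flat}(1), used with $K_G$, turns it into a flat connection $\nabla_1\in\bd+\hbar\cB^1$ with the same property. Choose $T_0\in1+\hbar\cB^0$ conjugating $\nabla_1$ to $\nabla_0$. None of this involves $L$ or $r$.

Now $\nabla_r$ and $\nabla_1\otimes1$ both commute with $\gamma'(\cH)$. Lemma \ref{lem:flat}(2), used with $K_G$, conjugates the first to the second by an element $T'$ commuting with $\gamma'(\cH)$. Taking $T=(T_0\otimes1)T'$ in \S\ref{sec:proofmain}, we get $\varphi=\Ad_{T_0}\circ\psi$.

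(2) Let $\psi_\mg:U_\hbar\mg\to\cB^0$ be the morphism $\psi$ attached to $\mh=\mg$. It restricts to $\psi$ on $\cH\subset U_\hbar\mg$, and its image commutes with $\bd$ by Remark \ref{rmq:const}. We claim that $\nabla_0$ commutes with $\psi_\mg(U_\hbar\mg)$ and that $F$ commutes with $\Delta'\psi_\mg(U_\hbar\mg)$. This is clear if $Z=0$. If $\delta_\mg$ is a coboundary, it holds because the iterations of \S\ref{sec:U} use $\psi_\mg(U_\hbar\mg)$-bimodule maps.

So $\psi_\mg$ maps $U_\hbar\mg$ to $\cU$ and respects coproducts. It is an isomorphism, being one modulo $\hbar$. In particular $\Delta$ is coassociative, so $\Phi$ is invariant. In the proof of (1) we can now take $\nabla_1=\nabla_0$ and $T_0=1$, which gives $\varphi=\psi$. $\Box$

\subsection{The linear base (proof of Corollary \ref{cor}(2))}

Here $\cH=U\mh[[\hbar]]$ and $\cU=U\mg[[\hbar]]$, and by Theorem \ref{thm:constant}(2) it only remains to identify $\cL$. By Lemma \ref{lem:prim} the commutator with $x\in\mh$ is the biderivation of $\cA$ induced by $\mathrm{ad}_x$. It commutes with $w\mapsto\hat w$, so the action of $\mh$ on $\cL$ is undeformed. Since $\delta_\mh=0$, each term of order $\hbar^n$ in $\gamma$ contains exactly $n$ derivatives $\partial^i$, and its other factors come from $\mh$ and preserve the degree of polynomials. Hence $\gamma(x)=1\otimes x+\hbar x\otimes1$ for every linear function $x\in\mh\subset\mO_U$. Writing $*$ for the product of $\cL$, (\ref{eq:comm}) now reads $x*\ell-\ell*x=\hbar\,x\act\ell$.

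It follows that $\sigma:x^n\mapsto x*\cdots*x$ is an $\mh$-equivariant algebra morphism $(\Sym(\mh)[[\hbar]],*_{PBW})\to\cL$, which carries the shift $f(\lambda)\mapsto f(\lambda+\hbar h)$ to $\gamma$. As in \cite[\S1.4]{AC}, $\sigma=\id+O(\hbar)$ is a series of differential operators, because $*$ is bidifferential. So $\sigma$ extends to an automorphism of $\mO_U[[\hbar]]$. It still intertwines the products, actions and coactions, since polydifferential operators are determined by their values on polynomials. $\Box$

\subsection{The Poisson-Lie base (proof of Corollary \ref{cor}(1))}\label{sec:PL}

Let $C=U\md/(U\md)\mh$, so that $L=\kk[[H^*]]=C^*$. The base algebra used in \cite{EEM1} is
$$
\cH'=\{a\in\cH\ |\ (\id-\varepsilon)^{\otimes n}\Delta^{(n)}a=O(\hbar^n)\textrm{ for all }n\}\,,
$$
with the adjoint action and the coproduct. By Drinfeld's duality principle \cite{G} it is a flat deformation of $L$. The class of $a$ is the function whose iterated derivatives at the identity are the coefficients of $\hbar^{-n}(\id-\varepsilon)^{\otimes n}\Delta^{(n)}a$ modulo $\hbar$.

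\begin{prop}\label{prop:PL}
There is an isomorphism $\cL\to\cH'$ of module and comodule algebras which is the identity modulo $\hbar$.
\end{prop}

Granting this, Theorem \ref{thm:constant}(2) shows that $\Psi=J^{-1}$ is a quantization of $-r$ in the sense of \cite[\S1.6]{EEM1}, and Corollary \ref{cor}(1) follows.

To prove the proposition we construct an invariant character of $\cL$. In this subsection $M$ and $\sF$ refer to $\mh$, and associativity constraints are omitted from the notation. With their undeformed structure maps $\Delta_C$ and $m$, $C$ is a coalgebra and $L$ an algebra in $\cD_\mh$, because $t\circ\Delta_C=0$ and $m\circ t=0$ (see \cite[Proposition 2]{S}). The first lemma is a form of the doubling property of even associators \cite{LM}.

\begin{lem}\label{lem:pairing}
There is a morphism $\mathrm{ev}:C\otimes L\to\kk$ in $\cD_\mh$, equal to the usual pairing modulo $\hbar$, such that
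$\mathrm{ev}(\id\otimes m)=\mathrm{ev}(\id\otimes\mathrm{ev}\otimes\id)(\Delta_C\otimes\id\otimes\id)$.
\end{lem}
\begin{proof}
Nesting two usual pairings in $\cD_\mh$ gives a pairing of $Y'^*\otimes Y^*$ with $Y\otimes Y'$. It differs from the usual one by the action of an invariant element $\omega\in1+\hbar(U\md)^{\otimes2}[[\hbar]]$, independent of $Y$ and $Y'$. For nested pairings, the transposes of the braiding and of the associativity constraint are those of the duals. The same is true for the usual pairings: transposition fixes $t$ and reverses products, and the reverse of an even associator is its inverse. Therefore $\omega$ is symmetric, and twisting by $\omega$ fixes the associator.

So the leading term of $\omega-1$ is a symmetric invariant $2$-cocycle of the coalgebra $U\md\cong\Sym(\md)$. It is the coboundary of a central element, because the cobar complex splits $GL(\md)$-equivariantly (compare \cite[\S3]{Dr1}). By induction, $\omega=\Delta(\nu)(\nu\otimes\nu)^{-1}$ for a central $\nu=1+O(\hbar)$. The usual pairing composed with $\id\otimes\nu$ has the required property.
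\end{proof}

\begin{lem}\label{lem:X}
There is $X\in\cA^1$, congruent modulo $\hbar$ to $1\in C[-1]\subset W$, which commutes with $\cH$ and satisfies $DX=X^2$.
\end{lem}
\begin{proof}
By functoriality we may replace $W$ by $C[-1]$ in the definition of $\ma=\mh\ltimes\mn$. We omit the shift from the notation.

{\em Step 1: a description of $\cA$.} The functor $\sG(Y)=Y/\mn Y$ from $\cD_\ma$ to $\cD_\mh$ is braided comonoidal, and sends $M_\ma=U\ma$ to $M$. Let $N=U\ma/(U\ma)\mh$, a quotient coalgebra of $M_\ma$. As in \cite[Example 3]{S}, the construction of \S\ref{sec:Q} makes $R=\sG(N\otimes N)\cong U\mn$ an algebra in $\cD_\mh$, with product $m_R$ and with $R^1=C$.

Use the coproducts to map the first, the inner and the last factors of a tensor power of $M_\ma$ to $M_\ma\otimes N$, $N\otimes M_\ma\otimes N$ and $N\otimes M_\ma$ respectively. The comonoidal structure of $\sG$ then gives maps
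$$
\sG(M_\ma^{\otimes2})\to M\otimes R\otimes M\,,\qquad\sG(M_\ma^{\otimes3})\to M\otimes R\otimes M\otimes R\otimes M\,,
$$
which are isomorphisms because they are so modulo $\hbar$. By coassociativity they identify the map $\tau$ for $\ma$ with the map $\tau$ for $\mh$ at the middle factor $M$. By the definition of $m_R$, they identify $\id\otimes\varepsilon\otimes\id$ with the counit of the middle factor followed by $m_R$. Thus $\cA=\sF(M\otimes R\otimes M)$, and its product is obtained by applying $\tau^{-1}$, the middle counit, and $m_R$.

For $w\in C$, the element $w_{(1)}\otimes1\otimes1\otimes w_{(2)}$ of $N^{\otimes4}$ is killed by every $t^{i,j}$, because $\mh$ kills $1\in N$ and $t\circ\Delta_C=0$. So the associators act trivially on it, and $m_R\Delta_C$ is undeformed. In other words $D=m_R\Delta_C$ on $R^1$.

{\em Step 2: a natural transformation.} The dual of $\sF(Y)$ is $\mathrm{Hom}_\md(Y,L)$, and the transpose of $c$ is $f\otimes f'\mapsto m(f\otimes f')$. Through $\mathrm{ev}$, we identify $\sF(Y)$ with the $\md$-coinvariants of $C\otimes Y$. Then $\Delta_C$ induces natural maps $\eta_Y:\sF(Y)\to\sF(C\otimes Y)$. Denoting the braiding by $\beta$, we have
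\begin{align}
c\circ\eta_{Y\otimes Y'}&=(\eta_Y\otimes\id)\circ c\,,\label{eq:e1}\\
c\circ\sF(\beta_{C,Y}\otimes\id)\circ\eta_{Y\otimes Y'}&=(\id\otimes\eta_{Y'})\circ c\,,\label{eq:e2}\\
\eta_{C\otimes Y}\circ\eta_Y&=\sF(\Delta_C\otimes\id)\circ\eta_Y\,.\label{eq:e3}
\end{align}
Indeed, take $f:C\otimes Y\to L$ and $f':Y'\to L$. By Lemma \ref{lem:pairing}, the transposes of both sides of (\ref{eq:e1}) send $f\otimes f'$ to the functional
$\mathrm{ev}(\id\otimes\mathrm{ev}\otimes\id)(\id\otimes\id\otimes f\otimes f')(\Delta_C^{(3)}\otimes\id)$ on $C\otimes Y\otimes Y'$. Equation (\ref{eq:e2}) follows from (\ref{eq:e1}) and naturality, since $\sF$ is braided and $\beta_{C,Y}\otimes\id=\beta_{C\otimes Y',Y}(\id\otimes\beta_{Y',Y}^{-1})$. Equation (\ref{eq:e3}) is the coassociativity of $C$.

{\em Step 3.} Define
$$
\zeta=\sF(\beta_{C,M}\otimes\id)\circ\eta_{M\otimes M}:\ \cH\longrightarrow\sF(M\otimes C\otimes M)=\cA^1\,.
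$$
Let $h,h'\in\cH$ and $z=\tau^{-1}(h\otimes h')\in\sF(M^{\otimes3})$. For $j=1,2$, let $z_j$ be obtained from $\eta(z)$ by braiding $C$ past the first $j$ factors $M$. By (\ref{eq:e1}) and (\ref{eq:e2}), $\tau z_1=\zeta(h)\otimes h'$ and $\tau z_2=h\otimes\zeta(h')$. The middle counit sends both $z_1$ and $z_2$ to $\zeta(hh')$. Hence $\zeta(h)h'=h\zeta(h')=\zeta(hh')$.

Next apply $\eta$ to $z_2$, and braid the new factor $C$ past the first factor $M$. The result is sent by $\tau$ to $\zeta(h)\otimes\zeta(h')$. By (\ref{eq:e3}), the middle counit sends it to $\sF(\id\otimes\Delta_C\otimes\id)\zeta(hh')$. By Step 1 this gives $\zeta(h)\zeta(h')=D\zeta(hh')$. We take $X=\zeta(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:PL}]
By (\ref{eq:pbw}), $\cA/(\ker\varepsilon_\cH)\cA$ is $\bigoplus_nW^{\otimes n}[[\hbar]]$. Let $\chi\in L^*[[\hbar]]$ be the class of $X$. The relation $Xh=hX$ says that $\chi(h\act\ell)=\varepsilon(h)\chi(\ell)$. The class of $X^2$ is then $\chi\otimes\chi$, so $DX=X^2$ says that $\chi$ is a character of $\cL$. Modulo $\hbar$ it is the evaluation at the identity $e\in H^*$.

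The map $j=(\id\otimes\chi)\gamma:\cL\to\cH$ is a morphism of comodule algebras. It is equivariant for the adjoint action by (\ref{eq:yd}). Moreover
$$
(\id-\varepsilon)^{\otimes n}\Delta^{(n)}j(\ell)=\hbar^n\sum h_{i_1}\otimes\cdots\otimes h_{i_n}\,(\partial^{i_n}\cdots\partial^{i_1}\ell)(e)+O(\hbar^{n+1})\,.
$$
So $j$ maps $\cL$ to $\cH'$ and reduces to the identity of $L$. Hence it is an isomorphism.
\end{proof}

\section{Two counterexamples}

Both examples contain the Heisenberg algebra $\me=\langle p,q,z\rangle$, with $[p,q]=z$. We grade it by $\deg p=\deg q=1$ and $\deg z=2$. The elements $z\wedge p$ and $z\wedge q$ of $U\me\otimes U\me$ are $\me$-invariant, but their commutator is
\begin{equation}\label{eq:heis}
[z\wedge p,z\wedge q]=z^2\otimes z+z\otimes z^2\neq0\,.
\end{equation}

\subsection{No equivariant twist (proof of Theorem \ref{thm:counter}(1))}

Let $\mathfrak u=\me\oplus\kk y$ with $y$ central. Let $\mg=\kk s\ltimes\mathfrak u$, where $s$ acts on $p,q,z,y$ with weights $-1,2,1,3$. Setting $\delta(y)=z\wedge q$, and $\delta=0$ on $s,p,q,z$, makes $\mg$ a Lie bialgebra. The element $r=z\wedge p$ is invariant and $[r,r]=d_\mg r=0$. So $\pm r$ are constant dynamical $r$-matrices for $\mh=\mg$ and $Z=0$.

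Suppose that $r$ has a quantization $\Psi$ in the sense of \cite{EEM1}, for some quantization $\cH$ of $\mg$. Applying the counit to the last factor of $\hbar^{-1}(\Psi-1)$, we get an element $\hat A\in\cH\otimes\cH$ that commutes with $\Delta(\cH)$ and whose reduction $A$ satisfies $A-A^{2,1}=z\wedge p$. The element $A$ is invariant. Viewed as a polynomial through symmetrization, it is killed by $z_1\partial_{s_1}+z_2\partial_{s_2}$ and by $y_1\partial_{s_1}+y_2\partial_{s_2}$. Hence $A\in U\mathfrak u\otimes U\mathfrak u$.

Symmetric $2$-cocycles of the coalgebra $U\mg$ are coboundaries, so $y$ has a lift $\hat y$ with $\Delta\hat y=\hat y\otimes1+1\otimes\hat y+\frac\hbar2z\wedge q+O(\hbar^2)$. Put $\bar\mg=\mg/\kk y$. For $a\in U\mathfrak u$ with lift $\hat a$, the class $E(a)$ of $\hbar^{-1}[\hat y,\hat a]$ in $U\bar\mg$ does not depend on the lift, and $E$ is a derivation. For any lift $\hat X$ of $X\in U\mathfrak u\otimes U\mathfrak u$, the class of $\hbar^{-1}[\Delta\hat y,\hat X]$ in $U\bar\mg\otimes U\bar\mg$ is
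$$
(E\otimes\id+\id\otimes E)X+\tfrac12[z\wedge q,X]\,.
$$
Taking $\hat X=\Delta\hat a$ with $a\in\mathfrak u$ shows that $E(a)$ is primitive. So $E(\mathfrak u)\subset\bar\mg$, and the component $E_3$ of $E$ of weight $3$ sends $p$ to a multiple $\alpha q$ and kills $q,z,y$.

Now take $\hat X=\hat A$. Since $A$ has weight $0$, the component of weight $3$ gives
$$
(E_3\otimes\id+\id\otimes E_3)\bar A+\tfrac12[z\wedge q,\bar A]=0\,,
$$
where $\bar A$ is the image of $A$ in $U\me\otimes U\me$. The skew-symmetric part of degree $3$ of this equation is $\frac\alpha2z\wedge q=0$, so $\alpha=0$. The symmetric part is then $\frac14[z\wedge q,z\wedge p]=0$, which contradicts (\ref{eq:heis}). $\Box$

\subsection{No constant embedding (proof of Theorem \ref{thm:counter}(2))}

Let $\mg=\mh=\me\oplus\kk x\oplus\kk y$ with $x,y$ central. Set $\delta_\mh(x)=2z\wedge p$, $\delta_\mh(y)=2z\wedge q$, $\delta_\mh(\me)=0$, and $\delta_\mg=0$, $Z=0$. In coordinates $(a,b,u,v,t)$ on the nilpotent group $H^*$, the double acts by
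\begin{gather*}
\partial^p=\partial_a-t\partial_u\,,\quad\partial^q=\partial_b-t\partial_v\,,\quad\partial^x=\partial_u\,,\quad\partial^y=\partial_v\,,\quad\partial^z=\partial_t+a\partial_u+b\partial_v\,,\\
p\mapsto t\partial_b\,,\quad q\mapsto-t\partial_a\,,\quad x\mapsto t^2\partial_b+\tfrac{t^3}3\partial_v\,,\quad y\mapsto-t^2\partial_a-\tfrac{t^3}3\partial_u\,,\quad z\mapsto0\,.
\end{gather*}
On $U=\{t\neq0\}$ put $\tilde x=x-tp$, $\tilde y=y-tq$ and
\begin{gather*}
r=3t^{-3}\,\tilde x\wedge\tilde y+x\wedge y+z\wedge w\,,\\
w=3t^{-3}(a\tilde y-b\tilde x)+3t^{-4}\big(v(3x-tp)-u(3y-tq)\big)\,.
\end{gather*}
We have $[p,r]=3t^{-2}z\wedge\tilde x=-p\act r$ and $[q,r]=3t^{-2}z\wedge\tilde y=-q\act r$, while $x\act r=2z\wedge p$ and $y\act r=2z\wedge q$. This is (\ref{eq:inv}). Both $\frac12[r,r]$ and $\sum_ih_i\wedge\partial^ir$ equal $9t^{-4}z\wedge\tilde x\wedge\tilde y$, which gives (\ref{eq:cdybe}).

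As in \cite{AC}, $r$ is called symplectic if the bivector $\pi_{H^*}+\sum_i\partial^i\wedge h_i+r$ on $U\times G$ is nondegenerate. Here $\pi_{H^*}=\sum_i\partial^i\otimes(h_i\act)$, and $\mg$ acts on its group $G$ by left invariant vector fields. In our case the bivector equals
$$
t\Big(\partial_a-\frac qt\Big)\wedge\Big(\partial_b+\frac pt\Big)+\frac{t^3}3\Big(\partial_u-\frac{3\tilde y}{t^3}\Big)\wedge\Big(\partial_v+\frac{3\tilde x}{t^3}\Big)-\frac{p\wedge q}t+x\wedge y+(\partial^z-w)\wedge z\,,
$$
so it is nondegenerate.

A constant embedding would be an algebra isomorphism $\cH\cong U\mh[[\hbar]]$. We show that there is none, for any quantization $\cH$ of $\mh$; see \cite[\S7]{Ch} for an earlier example of a quantized enveloping algebra with a nontrivially deformed product. Transport the coproduct to $U\mh[[\hbar]]$, and let $A$ and $B$ be the coefficients of $\hbar$ in $\Delta x$ and $\Delta y$. Since $x$ and $y$ are central, $A$ and $B$ are invariant and $[A,B]=0$. Modulo $x$ and $y$ we can write $A=z\wedge p+A'$ and $B=z\wedge q+B'$, with $A',B'\in U\me\otimes U\me$ symmetric and invariant. The symmetric part of $[A,B]=0$ is
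$$
[A',B']+[z\wedge p,z\wedge q]=0\,.
$$
Invariants correspond to polynomials killed by $z_1\partial_{p_1}+z_2\partial_{p_2}$ and $z_1\partial_{q_1}+z_2\partial_{q_2}$. Those of degree at most $3$ are spanned by $1$, $z_1$, $z_2$, $z\wedge p$ and $z\wedge q$, so the symmetric ones among them are central. Hence $[A',B']$ has no component of degree less than $8$. But the commutator (\ref{eq:heis}) has degree $6$, a contradiction. $\Box$

\end{document}
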